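\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\jap}[1]{\langle #1\rangle}

\begin{document}

\title[Three-body scattering with time-periodic potentials]{Asymptotic completeness of three-body scattering with time-periodic short-range potentials}
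\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider three quantum particles in $\R^n$, $n\geq 2$, interacting through smooth short-range pair potentials which are periodic in time. We show that there is no state whose kinetic energy escapes to infinity. Combined with a recent reduction due to Skibsted, this proves asymptotic completeness. The potentials need not be small, and nothing is assumed about eigenvalues or resonances of the pairs. In particular, the result covers the three-body AC-Stark effect. The proof treats the interaction as a source term in the free Schr\"odinger equation, following an idea of Dybalski and G\'erard. Its main step shows that a fast wave emitted by a pair is too strongly diffracted to hit the third particle.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A scattering theory is asymptotically complete if every unbound state is described at large times by freely moving clusters. For static short-range potentials this was proved in \cite{En83} for three particles and in \cite{SiSo87,Gr90} for any number $N$ of particles; see also \cite{DG97}. These proofs start by localizing the state in energy. That step is not available when the potentials are periodic in time, as happens for charged particles in an oscillating electric field. The system can then absorb any number of quanta, and one has to exclude that it accelerates forever.

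For two particles the time-periodic problem was solved by Yajima and Howland \cite{Ya77,Ho79}. For three particles Nakamura \cite{Na86} obtained completeness under strong conditions, which include exponential decay of the potentials. For arbitrary $N$ there is a recent result of Yajima for small potentials (see the discussion in \cite{Sk26}). M\o ller and Skibsted \cite{MS04} developed the spectral theory of the monodromy operator for general $N$ and excluded singular continuous spectrum.

The work closest to ours is that of Skibsted \cite{Sk26}, where completeness for $N\geq3$ is stated as a conjecture. He proves that the channel wave operators exist and that their ranges span the unbound states of finite asymptotic energy. For $N=3$ he shows that the only possible obstruction to completeness is a non-zero state such that
\begin{equation}\label{ie-intro}
\lim_{t\to\infty}\|\one(|p|\leq E)\psi(t)\|=0\quad\text{for every }E>0 .
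\end{equation}
The existence of such states is left open there.

In this paper we show that they do not exist if the space dimension is at least two and the pair potentials are smooth symbols of order $-1-\mu$, for any $\mu>0$ (Thm.~\ref{no-ie}). This settles the three-body conjecture in this class (Thm.~\ref{AC}). It applies in particular to three charged particles in $\R^3$ with such static interactions, placed in a periodic electric field of zero mean and arbitrary strength (Cor.~\ref{Stark}).

The mechanism which has to be ruled out is the following. A pair stays together for a very long time, then absorbs many quanta and breaks up at high speed. One fragment catches up with the third particle and forms a new long-lived pair, and the cycle repeats at a higher speed. Each absorption is slow, but it need not be improbable, since the pair can wait. Without information on the two-body dynamics near thresholds, we therefore do not try to show that the break-up is unlikely. We show that the fragment misses.

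Let us describe the ingredients of the proof. Its scheme comes from the work of Dybalski and G\'erard on particle detectors in relativistic quantum field theory \cite{DG12}. They view the wave function as a solution of the free equation with a source term, and use only that the source is located near the collision set. The usual large velocity estimate is unavailable in their setting, so they replace it by an independent argument and combine it with a phase-space propagation estimate. We proceed in the same order.

Our large velocity estimate says that momenta grow more slowly than any power of $t$. It resembles Bourgain's bound on Sobolev norms \cite{Bo99}, but its proof uses momentum cutoffs adapted to the collision planes. Our phase-space estimate is a logarithmic version of those of Enss and Graf. Together they show that a state satisfying (\ref{ie-intro}) has, at arbitrarily late times $T$, a fraction of order at least $1/\log T$ in a region
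\[
x/T\approx p\approx\xi,\qquad 1\ll|\xi|\leq T^{\eps}.
\]
As in Enss' method, we then prove that this part evolves like a pair and a free particle for all $t\geq T$, up to an error which is a negative power of $T$.

This last step is the main new one. Let $u$ solve the Schr\"odinger equation in which only one pair interacts, through a potential $W$. Let $f$ be a cutoff to large relative momenta of the pair. Then
\begin{equation}\label{source-intro}
\ii\partial_t(fu)=\tfrac12p^2(fu)+fWu .
\end{equation}
We know nothing about the time dependence of the source $fWu$. Nevertheless, the wave it emits has angular momentum at most $t^{4\eps}$, and so cannot be concentrated in a narrow set of directions. On the other hand, coming within distance $t^{1-\delta}$ of the third particle requires a direction in a very narrow set if $\delta\gg\eps$. We discard this small part of the wave and apply Cook's method to the rest. The suppression of rescattering by dispersion is familiar from \cite{IO72}, where the potentials are weak. Here we obtain it at any coupling by averaging over rotations of the pair.

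We do not prove the conjecture of \cite{Sk26} in full. In one space dimension there is no diffraction, and our argument does not apply. For $N\geq4$ the fragments can have internal dynamics of their own, which we do not control. Finally, we need more than the two derivatives of the potentials assumed in \cite{Sk26}.

The paper is arranged as follows. Sect.~\ref{framework} describes the model and states the results. Sect.~\ref{prep} collects facts on wave packets and rotations. In Sect.~\ref{reduction} we reduce Thm.~\ref{no-ie} to two propositions. The first is proved in Sect.~\ref{propagation} by propagation estimates, and the second in Sect.~\ref{source} by an analysis of (\ref{source-intro}). Appendix~\ref{app} contains two standard estimates for the free equation.

\section{Framework and results}\label{framework}

In this section we introduce the model, recall what is known about it and state our theorems.

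\subsection{Three-body Hamiltonians}

Let $n\geq2$ and $m_1,m_2,m_3>0$. The configuration space in the center of mass frame is
\[
X:=\Big\{(x_1,x_2,x_3)\in(\R^n)^3 : \sum m_ix_i=0\Big\},\qquad x\cdot y:=\sum m_i\,x_i\cdot y_i .
\]
For a pair $a=\{i,j\}$ we set $X_a:=\{x\in X:x_i=x_j\}$ and $X^a:=X_a^\perp$, and we write $x=(x^a,x_a)$. Using Jacobi coordinates we identify $X^a$ and $X_a$ isometrically with $\R^n$. Then $x^a$ is a multiple of $x_i-x_j$, and for $b\neq a$
\begin{equation}\label{jacobi}
x^b=c_{ab}\,x^a+d_{ab}\,x_a,\qquad c_{ab}^2+d_{ab}^2=1,\quad c_{ab}d_{ab}\neq0 .
\end{equation}
In particular $X_a\cap X_b=\{0\}$. The momentum $p=-\ii\nabla$ is decomposed in the same way. On $\cH:=L^2(X)$ we consider
\[
H(t):=\tfrac12p^2+V(t,x),\qquad V(t,x):=\sum_aV_a(t,x^a).
\]
We make the following assumption throughout, with $\jap{x}:=(1+|x|^2)^{1/2}$.

\begin{condition}\label{cond}
Each $V_a\in C^2(\R\times\R^n)$ is real, $1$-periodic in $t$ and smooth in $x$. There is $\mu\in(0,1)$ such that for $k=0,1$ and all multi-indices $\gamma$ the function $\partial_t^k\partial_x^\gamma V_a$ is continuous and
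\begin{equation}\label{symbol}
|\partial_t^k\partial_x^\gamma V_a(t,x)|\leq C_\gamma\jap{x}^{-1-\mu-|\gamma|}.
\end{equation}
\end{condition}

We denote by $U(t,s)$ the propagator of $H(t)$ and write $\psi(t):=U(t,0)\psi$. The propagator of $\frac12(p^a)^2+V_a(t)$ on $L^2(X^a)$ is denoted by $U^a(t,s)$, and we set
\[
U_a(t,s):=U^a(t,s)\otimes\e^{-\ii(t-s)p_a^2/2},\qquad U_0(t):=\e^{-\ii tp^2/2},\qquad I_a:=V-V_a .
\]
These propagators preserve the Schwartz class.

\subsection{Relevant subspaces}

Let $\cH_{\rm pp}$ be the closed span of the eigenvectors of the monodromy operator $U(1,0)$. The \emph{channel wave operators} are given by
\[
W_0^\pm\psi:=\lim_{t\to\pm\infty}U(0,t)U_0(t)\psi,\qquad
W^\pm_{a,\zeta}\,g:=\lim_{t\to\pm\infty}U(0,t)U_a(t,0)(\zeta\otimes g),
\]
where $\psi\in\cH$, $g\in L^2(X_a)$ and $\zeta$ runs through an orthonormal basis of eigenvectors of the pure point subspace of $U^a(1,0)$. Let $\cH^\pm_{\rm wave}$ be the closed span of their ranges. Following \cite{Sk26}, we define the \emph{increasing energy subspaces}
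\[
\cH_{\rm ie}^\pm:=\Big\{\psi\in\cH_{\rm pp}^\perp:\lim_{t\to\pm\infty}\|\one(|p|\leq E)\psi(t)\|=0\ \text{ for all }E>0\Big\}.
\]

Condition~\ref{cond} implies the standing hypothesis of \cite[Sect.~2.1]{Sk26}. We use the following two results. The first goes back to \cite{Ya77,Ho79} and is reproved under that hypothesis in \cite{Sk26}. For the second see \cite[Sect.~1.3]{Sk26}.

\begin{theorem}\label{known}
\emph{(1)} For each pair $a$, the wave operator $\text{\rm s-}\lim_{t\to\infty}U^a(0,t)\e^{-\ii t(p^a)^2/2}$ exists. Its range is the orthogonal complement of the eigenvectors of $U^a(1,0)$.

\emph{(2)} The channel wave operators exist, their ranges are mutually orthogonal, and
\[
\cH_{\rm pp}^\perp=\cH^\pm_{\rm wave}\oplus\cH^\pm_{\rm ie}.
\]
\end{theorem}

\subsection{Results}

Our main result is the following.

\begin{theorem}\label{no-ie}
Let $n\geq2$ and assume Condition~\ref{cond}. Then $\cH^+_{\rm ie}=\cH^-_{\rm ie}=\{0\}$.
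\end{theorem}

It is proved in Sections~\ref{reduction}--\ref{source}. With Thm.~\ref{known}~(2) it gives at once:

\begin{theorem}\label{AC}
Let $n\geq2$ and assume Condition~\ref{cond}. Then asymptotic completeness holds:
\[
\cH^+_{\rm wave}=\cH^-_{\rm wave}=\cH_{\rm pp}^\perp .
\]
\end{theorem}

\begin{corollary}\label{Stark}
Let $n\geq2$. Let $V_{ij}\in C^\infty(\R^n)$ be real with $|\partial^\gamma V_{ij}(x)|\leq C_\gamma\jap{x}^{-1-\mu-|\gamma|}$ for some $\mu>0$ and all $\gamma$. Let $q_j\in\R$, and let $E:\R\to\R^n$ be continuous and $1$-periodic with mean zero. Then, after removal of the center of mass, the Hamiltonian
\[
\sum_{j=1}^3\Big(-\frac{\Delta_j}{2m_j}-q_jE(t)\cdot x_j\Big)+\sum_{i<j}V_{ij}(x_i-x_j)
\]
is asymptotically complete, the field being included in the cluster dynamics.
\end{corollary}

\begin{proof}
A periodic Galilean transformation removes the field and replaces $V_{ij}(x)$ by $V_{ij}(x+c_{ij}(t))$, where $c_{ij}$ is $C^2$ and $1$-periodic. It intertwines the monodromy operators and the channel wave operators of the two problems, up to phases; see \cite{MS04} and \cite[Sect.~1.2--1.3]{Sk26}. The new potentials satisfy Condition~\ref{cond}, so Thm.~\ref{AC} applies.
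\end{proof}

\section{Preparations}\label{prep}

In this section we fix our notation and collect the properties of wave packets and rotations which we need.

\subsection{Notation}

\begin{itemize}
\item[-] We set $\sigma:=\min_{a\neq b}\min(|c_{ab}|,|d_{ab}|)$ and fix the constants
\[
\alpha:=\frac{\sigma}{40},\quad \beta:=\frac{\alpha}{10},\quad \nu:=\frac12+\frac\mu4,\quad
\delta:=\frac\mu4,\quad \kappa:=\frac{\delta}{16},\quad \eps:=\frac{\kappa}{3n}.
\]
\item[-] $\eta\in C_0^\infty(\R^n)$ is a radial function with $0\leq\eta\leq1$, equal to $1$ for $|x|\leq\frac12$ and to $0$ for $|x|\geq1$.
\item[-] $O(t^{-\infty})$ denotes a term whose norm is at most $C_mt^{-m}$ for every $m$.
\item[-] We say that $\Phi(t)\in\cH$ is \emph{concentrated in} $\Omega_t\subset X$ if $\one(x\notin\Omega_t)\Phi(t)=O(t^{-\infty})$.
\end{itemize}

\subsection{Wave packets}

Let $\phi$ be a radial Schwartz function on $X$ with $\|\phi\|=1$ and $\supp\widehat\phi\subset\{|k|\leq1\}$. For $T\geq1$ and $z=(y,k)\in X\times X$ we set
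\[
\phi^T_z(x):=T^{-n/2}\phi\big((x-y)/\sqrt T\big)\,\e^{\ii k\cdot(x-y)} .
\]
For a Borel set $\cE\subset X\times X$ and $\psi\in\cH$ we define
\[
\Op_T(\cE):=(2\pi)^{-2n}\int_\cE|\phi^T_z)(\phi^T_z|\,dz,\qquad \m_T[\psi](\cE):=(\psi|\Op_T(\cE)\psi).
\]
Then $\Op_T(X\times X)=\one$, so $\m_T[\psi]$ is a measure of mass $\|\psi\|^2$. Since $0\leq\Op_T(\cE)\leq\one$, we have
\begin{equation}\label{op-m}
\|\Op_T(\cE)\psi\|^2\leq\m_T[\psi](\cE).
\end{equation}
The $y$-marginal of $\m_T[\psi]$ is the convolution of $|\psi|^2$ with $|\phi_0^T|^2$. The $k$-marginal is the convolution of $|\widehat\psi|^2$ with a probability density supported in $\{|k|\leq T^{-1/2}\}$.

Rescaling to $T=1$ and integrating by parts in $k$, we get for all $m$
\begin{equation}\label{packet}
\|\one(|x-y-sk|\geq\lambda)U_0(s)\phi^T_{y,k}\|\leq C_m(\lambda/\sqrt T)^{-m}\quad\text{if }\lambda\geq2|s|/\sqrt T .
\end{equation}
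This uses only the support of $\widehat\phi$ and bounds on its derivatives.

\begin{lemma}\label{transport}
Let $T\geq16$, $\cE\subset\{|z|\leq T^2\}$ and $\|\psi\|\leq2$. Then for $t\geq T$ the vector $U_0(t-T)\Op_T(\cE)\psi$ is concentrated within distance $tT^{-1/4}$ of the set
\[
\{y+(t-T)k:(y,k)\in\cE\},
\]
uniformly in $T$, $\cE$ and $\psi$.
\end{lemma}

\begin{proof}
We apply (\ref{packet}) with $\lambda=tT^{-1/4}$, so that $\lambda/\sqrt T\geq t^{1/4}$, and integrate over $\cE$. The volume of $\cE$ is bounded by a power of $t$.
\end{proof}

\subsection{Rotations of a pair}

Fix a pair $a$. A rotation $R\in SO(n)$ acts on phase space by rotating $y^a$ and $k^a$, and on $\cH$ by a unitary $\Gamma(R)$ which rotates $x^a$. We denote by $dR$ the normalized Haar measure. Let $\Pi_\ell$ be the projection on the spherical harmonics of degree at most $\ell$ in the variable $x^a$. It commutes with $U_0(t)$ and with radial functions of $x^a$ and of $p^a$.

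\begin{lemma}\label{averaging}
Let $\ell\geq1$ and $\psi=\Pi_\ell\psi$. Then for all Borel sets $\cE$
\[
\m_T[\psi](\cE)\leq C\ell^{2n}\|\psi\|^2\sup_z\int\one(Rz\in\cE)\,dR .
\]
\end{lemma}

\begin{proof}
The matrix coefficients of the representations of $SO(n)$ on harmonics of degree at most $\ell$ span a translation invariant space of functions on $SO(n)$, of dimension $M\leq C\ell^{2n}$. By invariance, its reproducing kernel equals $M$ on the diagonal. Hence each of its elements satisfies $|h(1)|^2\leq M\int|h|^2dR$. We apply this to $h(R)=(\phi^T_z|\Gamma(R)\psi)$ and integrate over $z\in\cE$. Since $\phi$ is radial, we obtain
\[
\m_T[\psi](\cE)\leq M\int\m_T[\Gamma(R)\psi](\cE)\,dR=M\iint\one(Rz\in\cE)\,dR\,d\m_T[\psi](z).\qedhere
\]
\end{proof}

\begin{lemma}\label{angular}
Let $\ell,r,K\geq1$ and $m\in\mathbb N$.

\emph{(1)} If $g$ is radial, $|g|\leq1$ and $\supp g\subset\{|k|\leq2K\}$, then
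\[
\|(\one-\Pi_\ell)g(p^a)\eta(x^a/r)\|\leq C_m(rK/\ell)^m.
\]

\emph{(2)} If $|\partial^\gamma h(x)|\leq C_\gamma\jap{x}^{-|\gamma|}$ for all $\gamma$, then $\|(\one-\Pi_\ell)h(x^a)\Pi_{\ell/2}\|\leq C_m\ell^{-m}$.
\end{lemma}

\begin{proof}
(1) Let $L^2$ be the squared angular momentum of the pair. It is at least $\ell^2$ on the range of $\one-\Pi_\ell$, and it commutes with $g(p^a)$. The operator $L^{2m}$ is a linear combination of terms $(p^a)^{\gamma}(x^a)^{\gamma'}$ with $|\gamma|,|\gamma'|\leq2m$. Hence $\|L^{2m}g(p^a)\eta(x^a/r)\|\leq C_m(rK)^{2m}$, which gives the claim.

(2) The angular derivatives of $h$ are bounded uniformly in the radius. So the part of its expansion in harmonics of degree larger than $\ell/2$ is uniformly $O(\ell^{-\infty})$. Multiplication by the remaining part maps the range of $\Pi_{\ell/2}$ into the range of $\Pi_\ell$.
\end{proof}

\section{An intermediate reduction argument}\label{reduction}

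In this section we derive Thm.~\ref{no-ie} from two statements about the following regions of phase space.

\begin{definition}
A \emph{cell at time} $T$ is a set
\[
\cC=\big\{(y,k):|k-\xi|\leq\beta|\xi|,\ |y/T-\xi|\leq3\beta|\xi|\big\},
\]
where $\xi\in X$ and $\alpha^{-1}\leq|\xi|\leq T^\eps$.
\end{definition}

\begin{proposition}\label{occupied}
Let $\psi\in\cH^+_{\rm ie}$ and $\|\psi\|=1$. There are $c>0$, arbitrarily large times $T$ and cells $\cC$ at time $T$ such that $\m_T[\psi(T)](\cC)\geq c/\log T$.
\end{proposition}

\begin{proposition}\label{stable}
There are $C,T_0$ with the following property. For each cell $\cC$ at a time $T\geq T_0$ there is a pair $a$ such that
\[
\sup_{t\geq T}\big\|\big(U(t,T)-U_a(t,T)\big)\Op_T(\cC)\big\|\leq CT^{-\kappa}.
\]
\end{proposition}

Prop.~\ref{occupied} is proved in Sect.~\ref{propagation} and Prop.~\ref{stable} in Sect.~\ref{source}. Neither proof uses the periodicity of the potentials.

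\begin{proof}[Proof of Thm.~\ref{no-ie}]
We first note that for each pair $a$ and each $\varphi\in\cH$
\begin{equation}\label{tight}
\lim_{E\to\infty}\sup_{t\geq0}\|\one(|p|>E)U_a(t,0)\varphi\|=0 .
\end{equation}
By linearity and density it suffices to consider $\varphi=\zeta\otimes g$. By Thm.~\ref{known}~(1) we may also assume that $\zeta$ is an eigenvector of $U^a(1,0)$ or lies in the range of the two-body wave operator. In the first case the orbit $U^a(t,0)\zeta$ is precompact. In the second it is asymptotic to a free wave. In both cases (\ref{tight}) follows.

Suppose now that $\psi\in\cH^+_{\rm ie}$ and $\|\psi\|=1$. We take $T$ and $\cC$ as in Prop.~\ref{occupied}, with $T$ large, and set $\varphi:=\Op_T(\cC)\psi(T)$. For $t\geq T$ we have
\[
(\psi(t)|U(t,T)\varphi)=\m_T[\psi(T)](\cC)\geq c/\log T .
\]
By Prop.~\ref{stable} there is a pair $a$ such that
\[
|(\psi(t)|U_a(t,T)\varphi)|\geq c/\log T-CT^{-\kappa}>0\quad\text{for all }t\geq T .
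\]
But the left hand side tends to $0$ as $t\to\infty$, by (\ref{tight}) and the definition of $\cH^+_{\rm ie}$. Thus $\cH^+_{\rm ie}=\{0\}$. The case $t\to-\infty$ follows by complex conjugation, since $V(-t,x)$ also satisfies Condition~\ref{cond}.
\end{proof}

\section{Propagation estimates without energy conservation}\label{propagation}

In this section we prove Prop.~\ref{occupied}.

\subsection{Large velocity estimate}

The idea is that a cutoff to large momenta can be chosen to commute with the potential of any slow pair, while a fast pair spends little time in the range of its potential. The cutoffs are a momentum space analog of those of \cite{Gr90}.

\begin{proposition}\label{large}
For all $m\in\mathbb N$, $v\geq1$ and $t\geq t_0$,
\[
\|\one(|p|\geq v)U(t,t_0)\one(|p|\leq v/2)\|\leq C_m\jap{t-t_0}^{1/2}v^{-m}.
\]
The constants depend on the potentials only through the bounds (\ref{symbol}) with $k=0$.
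\end{proposition}

\begin{proof}
Let $u(t):=U(t,t_0)u_0$, where $u_0$ is a normalized Schwartz function with $\supp\widehat u_0\subset\{|k|\leq v/2\}$. Let $J=[t_0,t_1]$ with $|J|\geq1$, and let $\Omega:=\{k\in X:|k|>1/2\}$.

We call $\chi\in C_0^\infty(\Omega)$ \emph{adapted} if, for every pair $b$, the gradient of $\chi$ with respect to $k^b$ vanishes near $X_b$. A point of $\Omega$ lies in at most one of the planes $X_b$. So there are adapted functions with arbitrarily small support which equal $1$ near a given point: on $X_b$ we take a product $\chi_1(k^b)\chi_2(k_b)$. By a partition of unity, every $\chi\in C_0^\infty(\Omega)$ is a finite sum
\begin{equation}\label{decomp}
\chi=\sum_i\lambda_i\chi_i,\qquad \lambda_i\in C_0^\infty(X),
\end{equation}
with adapted $\chi_i$ supported in small balls centered in $\supp\chi$.

We prove by induction on $m\geq0$ that for all $b$ and all $\chi\in C_0^\infty(\Omega\setminus X_b)$
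\begin{equation}\label{induction}
\int_J\|\jap{x^b}^{-\nu}\chi(p/v)u(t)\|^2dt\leq C_{\chi,m}|J|v^{-m}.
\end{equation}
For $m=0$ this is trivial. Assume it for some $m$. Let $\chi$ be adapted and set $w:=\chi(p/v)u$. Then $w(t_0)=0$ and
\[
(\ii\partial_t-H)w=h:=\sum_b[\chi(p/v),V_b]u .
\]
Up to $O(v^{-M})$, with $M$ arbitrary, $[\chi(p/v),V_b]$ is a linear combination of the terms
\[
v^{-|\gamma|}(\partial^\gamma V_b)(\partial^\gamma\chi)(p/v),\qquad 1\leq|\gamma|<M,
\]
where the derivatives are taken along $X^b$. Each $\partial^\gamma\chi$ belongs to $C_0^\infty(\Omega\setminus X_b)$. We choose $\tilde\chi$ in this class and equal to $1$ near the supports of the $\partial^\gamma\chi$. If $\theta(x)$ is bounded with all its derivatives, then
\[
\chi(p/v)\,\theta\,(\partial^\gamma V_b)\,(\partial^\gamma\chi)(p/v)=(\chi\tilde\chi)(p/v)\,\theta\,(\partial^\gamma V_b)\,(\partial^\gamma\chi)(p/v)+O(v^{-\infty}).
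\]
Since $|\partial^\gamma V_b|\leq C\jap{x^b}^{-2\nu}$, the Cauchy-Schwarz inequality and (\ref{induction}) give
\begin{equation}\label{pairing}
\int_J|(\theta w|h)|\,dt\leq C|J|v^{-m-1}.
\end{equation}
Taking $\theta=1$ we obtain
\begin{equation}\label{sup}
\sup_{t\in J}\|\chi(p/v)u(t)\|^2\leq C|J|v^{-m-1}.
\end{equation}

Suppose in addition that $\chi$ is supported in $\{e\cdot k\geq2c\}$, for some $c>0$ and some unit vector $e\in X^b$. We set $\rho:=\jap{e\cdot x}^{-\nu}$ and $\theta:=\int_0^{e\cdot x}\jap{s}^{-2\nu}ds$, which is bounded. Then $\ii[H,\theta]=\rho\,(e\cdot p)\,\rho$. Since $\jap{p}\one(e\cdot p\leq cv)\rho\,\chi(p/v)=O(v^{-\infty})$, we get
\[
\frac{d}{dt}(w|\theta w)\geq cv\|\rho w\|^2-2|(\theta w|h)|-C_Mv^{-M}.
\]
We integrate over $J$ and use (\ref{pairing}), (\ref{sup}) and $\jap{x^b}^{-\nu}\leq\rho$. This gives (\ref{induction}) with $m+1$ for such $\chi$.

For a general $\chi\in C_0^\infty(\Omega\setminus X_b)$ we use (\ref{decomp}), with balls so small that each $\chi_i$ is of the type just treated. The operators $\jap{x^b}^{-\nu}\lambda_i(p/v)\jap{x^b}^{\nu}$ are bounded uniformly in $v\geq1$. This completes the induction.

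By (\ref{decomp}), estimate (\ref{sup}) now holds for all $m$ and all $\chi\in C_0^\infty(\Omega)$. We take $\chi=1$ on $\{1\leq|k|\leq2\}$, replace $v$ by $2^jv$ and sum over $j\geq0$.
\end{proof}

If $\psi$ is a Schwartz function, Prop.~\ref{large} gives $\|\one(|p|\geq v)\psi(t)\|\leq C_mt^{1/2}v^{-m}$ for $t,v\geq1$. Using also $\frac{d}{dt}\|x\psi(t)\|\leq\|p\psi(t)\|$, we obtain for every $\epsilon>0$
\begin{equation}\label{growth}
\|p\psi(t)\|^2+t^{-2}\|x\psi(t)\|^2\leq C_\epsilon t^{\epsilon},\qquad t\geq1 .
\end{equation}

\subsection{Phase-space propagation estimate}

For $\omega\geq2$ we introduce the bounded function
\[
G_{\omega,t}(y,k):=\frac{|k-y/t|^2}{\omega+|k|^2+|k-y/t|^2}.
\]

\begin{proposition}\label{phase}
There is $C_0$, independent of $\omega\geq2$, such that for all $\psi\in\cH$
\[
\limsup_{T\to\infty}\frac1{\log T}\int_1^T\Big(\int G_{\omega,t}\,d\m_t[\psi(t)]\Big)\frac{dt}t\leq\frac{C_0}{\omega}\|\psi\|^2 .
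\]
\end{proposition}

\begin{proof}
By density we may assume that $\psi$ is a normalized Schwartz function. For $t\geq1$ we set
\[
D:=p-\frac xt,\qquad B:=\tfrac12(p^2-D^2),\qquad \cN:=\omega+p^2+D^2 .
\]
The operator $B$ is self-adjoint, and $\e^{\ii sB}$ is a dilation conjugated by a phase. Its Heisenberg derivative is
\begin{equation}\label{DB}
\mathbf DB:=\partial_tB+\ii[H,B]=\frac1t\big(D^2-x\cdot\nabla V\big),
\end{equation}
where $x\cdot\nabla V=\sum_ax^a\cdot\nabla V_a$ is bounded. We have $[p_j,D_l]=\ii\delta_{jl}/t$, which implies
\begin{equation}\label{flow}
\e^{-\ii sB}D\e^{\ii sB}=\cosh(s/t)D+\sinh(s/t)p .
\end{equation}
Moreover $\cN$ is a harmonic oscillator, and the usual bound $\|p^2u\|+\|D^2u\|\leq C\|\cN u\|$ holds uniformly in $t$ and $\omega$. Thus $\omega^2+B^2\leq C\cN^2$, and by operator monotonicity
\begin{equation}\label{monotone}
|B|\leq C\cN,\qquad (\omega^2+B^2)^{-1/2}\geq c\,\cN^{-1}.
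\end{equation}

Our propagation observable is $F(B)$, where $F(\lambda):=\operatorname{arsinh}(\lambda/\omega)$. We have
\[
F'(\lambda)=(\omega^2+\lambda^2)^{-1/2}=\int h(s)\e^{\ii s\lambda}ds,\qquad F(\lambda)=\int h(s)\frac{\e^{\ii s\lambda}-1}{\ii s}\,ds,
\]
with $h(s)=\pi^{-1}K_0(\omega|s|)$ and $K_0$ the modified Bessel function. The function $h$ is positive, has integral $1/\omega$, and is $O(\e^{-\omega|s|})$ at infinity. Therefore
\[
\frac d{dt}(\psi(t)|F(B)\psi(t))=\int h(s)\int_0^1\big(\e^{-\ii\theta sB}\psi(t)\big|(\mathbf DB)\,\e^{\ii(1-\theta)sB}\psi(t)\big)\,d\theta\,ds .
\]
The second term in (\ref{DB}) contributes at most $C/(\omega t)$ in absolute value. In the first term we commute $D$ through the exponentials, using (\ref{flow}). By (\ref{growth}) the error is $O(t^{-2+\epsilon})$. With (\ref{monotone}) we get
\[
\frac d{dt}(\psi(t)|F(B)\psi(t))\geq\frac ct\,(D\psi(t)|\cN^{-1}D\psi(t))-\frac C{\omega t}-O(t^{-2+\epsilon}).
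\]
On the other hand, Jensen's inequality, (\ref{monotone}) and (\ref{growth}) give
\[
(\psi(T)|F(B)\psi(T))\leq\log\big(1+2(\psi(T)|\,|B|\psi(T))\big)\leq\epsilon\log T+O(1).
\]
Since $\epsilon>0$ is arbitrary, we conclude that
\[
\limsup_{T\to\infty}\frac1{\log T}\int_1^T(D\psi(t)|\cN^{-1}D\psi(t))\frac{dt}t\leq\frac{C_0}\omega .
\]

It remains to pass to the measures $\m_t$. Fix $\omega$ and regard $1/t$ as Planck's constant for the variables $x/t$ and $p$. By the semiclassical calculus (see e.g.\ \cite{Zw12}), $D\cdot\cN^{-1}D$ differs by $O(t^{-1})$ in norm from the Weyl quantization of $G_{\omega,t}$. The operator $\int G_{\omega,t}\,d\Op_t$ is the Weyl quantization of $G_{\omega,t}$ smoothed at scale $t^{-1/2}$ in $y/t$ and in $k$. Hence it equals $D\cdot\cN^{-1}D+O(t^{-1/2})$, which completes the proof.
\end{proof}

\subsection{Existence of occupied cells}

\begin{proof}[Proof of Prop.~\ref{occupied}]
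We write $\m_T$ for the probability measure $\m_T[\psi(T)]$, and fix $\omega\geq\max(\alpha^{-2},24C_0\beta^{-2})$. By Prop.~\ref{phase} there are arbitrarily large $T$ with $\int G_{\omega,T}\,d\m_T\leq2C_0/\omega$. For these $T$ we have $\m_T(G_{\omega,T}>\beta^2/3)\leq1/4$.

Since $\psi\in\cH^+_{\rm ie}$, we have $\m_T(|k|^2\leq\omega)\to0$. By Prop.~\ref{large} with $v=T^\eps/2$, also $\m_T(|k|\geq T^\eps)\to0$. If $|k|^2\geq\omega$ and $G_{\omega,T}(y,k)\leq\beta^2/3$, then $|k-y/T|\leq\beta|k|$. So for arbitrarily large $T$ the set
\[
\big\{(y,k):\alpha^{-1}\leq|k|\leq T^\eps,\ |k-y/T|\leq\beta|k|\big\}
\]
has measure at least $1/2$. The shell $\{\alpha^{-1}\leq|k|\leq T^\eps\}$ is covered by $O(\log T)$ balls $\{|k-\xi|\leq\beta|\xi|\}$ with centers in the shell. The corresponding cells cover the above set, and one of them has the required measure.
\end{proof}

\section{Scattering with source terms}\label{source}

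In this section we prove Prop.~\ref{stable}. We fix a cell $\cC$ with center $\xi$ at a large time $T$, and set
\[
v:=|\xi|\in[\alpha^{-1},T^\eps],\qquad \varphi:=\Op_T(\cC)\psi_0,\qquad\|\psi_0\|\leq1 .
\]
All estimates are uniform in $T$, $\xi$ and $\psi_0$. The function $\widehat\varphi$ is supported in $\{|k-\xi|\leq2\beta v\}$. By Lemma~\ref{transport},
\begin{equation}\label{free}
U_0(t-T)\varphi\ \text{ is concentrated in }\ \{|x-t\xi|\leq4\beta vt\}.
\end{equation}

If $|\xi^b|\geq\alpha v$ for all pairs $b$, then $|x^b|\geq t/2$ on this set. Hence $\|V_bU_0(t-T)\varphi\|\leq Ct^{-1-\mu}$ for all $b$. By Duhamel's formula, $U(t,T)\varphi$ and $U_a(t,T)\varphi$ are then both within $CT^{-\mu}$ of $U_0(t-T)\varphi$, for any $a$. So from now on we assume that
\[
|\xi^a|<\alpha v\quad\text{for some pair }a .
\]
In particular $\widehat\varphi$ is supported in $\{|k^a|\leq2\alpha v,\ |k|\leq2v\}$.

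\subsection{Slow and fast waves}

We truncate the potential of the pair:
\[
W(t,x^a):=V_a(t,x^a)\,\eta(x^a/t^{1-\delta}).
\]
For $t\geq1$ the function $W$ satisfies the bounds (\ref{symbol}) with $k=0$, and $|V_a-W|\leq Ct^{-1-\mu/2}$. Let $u$ be the solution of
\[
\ii\partial_tu=\tfrac12p^2u+Wu,\qquad u(T)=\varphi .
\]
Then
\begin{equation}\label{truncation}
\sup_{t\geq T}\|u(t)-U_a(t,T)\varphi\|\leq CT^{-\mu/2}.
\end{equation}
Prop.~\ref{large}, applied with $W$ as the only potential, gives
\begin{equation}\label{high}
\|\one(|p|\geq\lambda)u(t)\|\leq C_mt^{1/2}\lambda^{-m},\qquad\lambda\geq4v .
\end{equation}

Let $f:=\one-\eta(p^a/(8\alpha v))$. Its symbol vanishes for $|k^a|\leq4\alpha v$, so $f\varphi=0$, and $fu$ solves (\ref{source-intro}) with zero initial data. We split $fu$ according to the time of emission. Let
\[
t_0:=T,\qquad t_{j+1}:=t_j+t_j^{1-\kappa},\qquad \tau_j:=t_{j+2},
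\]
and set, for $t\geq t_j$ and with $t':=\min(t,t_{j+1})$,
\begin{equation}\label{Phi}
\begin{split}
\Phi_j(t)&:=-\ii\int_{t_j}^{t'}U_0(t-s)fW(s)u(s)\,ds\\
&\phantom{:}=U_0(t-t')fu(t')-U_0(t-t_j)fu(t_j).
\end{split}
\end{equation}
Then $fu(t)=\sum_{t_j\leq t}\Phi_j(t)$ and $\|\Phi_j(t)\|\leq2$. For $t\geq t_{j+1}$ the function $\Phi_j$ is a free wave. We note that
\begin{equation}\label{sum}
\sum_j\tau_j^{-\lambda}\leq C_\lambda T^{\kappa-\lambda}\quad\text{for }\lambda>\kappa,
\end{equation}
and that
\begin{equation}\label{delay}
t-s\geq t\Big(1-\frac{t_{j+1}}{\tau_j}\Big)\geq\tfrac12\,t\,\tau_j^{-\kappa}\quad\text{for }s\leq t_{j+1},\ t\geq\tau_j .
\end{equation}

\begin{lemma}\label{locations}
Uniformly in $j$:

\emph{(1)} $(\one-f)u(t)$ and $\Phi_j(t)$ are concentrated in $\{vt/2\leq|x_a|\leq2vt\}$.

\emph{(2)} $\|I_a(\one-f)u(t)\|\leq Ct^{-1-\mu}$ for $t\geq T$.

\emph{(3)} $\|I_a\Phi_j(t)\|\leq Ct^{-1-\mu}$ for $t_j\leq t\leq\tau_j$.

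\emph{(4)} $W\Phi_j(t)=O(t^{-\infty})$ for $t\geq\tau_j$.
\end{lemma}

\begin{proof}
(1) The motion in $x_a$ is free. So each of these vectors is obtained from $U_0(t-T)\varphi$ by an operator of norm at most $2$ which acts only on $L^2(X^a)$. The claim follows from (\ref{free}).

(2) If $|x_a|\geq vt/2$ and $|x^a|\leq10\alpha vt=\sigma vt/4$, then $|x^b|\geq\sigma vt/4$ for $b\neq a$, by (\ref{jacobi}). In view of (1), it suffices to show that $(\one-f)u(t)$ is concentrated in $\{|x^a|\leq10\alpha vt\}$. We have
\[
(\one-f)u(t)=U_0(t-T)\varphi-\ii\int_T^tU_0(t-s)(\one-f)W(s)u(s)\,ds .
\]
For the first term we use (\ref{free}). In the second, $W(s)$ is supported in $\{|x^a|\leq\alpha vt\}$, and we apply Lemma~\ref{kernel}~(1) with $\lambda=8\alpha v$.

(3) Again it suffices to show concentration in $\{|x^a|\leq10\alpha vt\}$. Let $K:=\tau_j^{2\eps}$. By (\ref{high}) and the second line of (\ref{Phi}), $\Phi_j(t)=\eta(p^a/K)\Phi_j(t)+O(t^{-\infty})$. We now use the first line of (\ref{Phi}) and Lemma~\ref{kernel}~(1) with $\lambda=K$. The lemma applies because $K(t-s)\leq Ct^{1-\kappa+2\eps}$ and $2\eps<\kappa$.

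(4) In the first line of (\ref{Phi}) we have $t-s\geq\frac12t^{1-\kappa}$ by (\ref{delay}). Both $W(t)$ and $W(s)$ are supported in $\{|x^a|\leq t^{1-\delta}\}$, and $\kappa<\delta$. The claim follows from Lemma~\ref{kernel}~(2).
\end{proof}

\subsection{Angular momentum of the emitted wave}

A fast wave with large angular momentum is far from $X_a$, where the potential is weak. The next lemma exploits this by iteration.

\begin{lemma}\label{low}
For $T\leq t\leq\tau$ and $\ell:=\tau^{4\eps}$ we have $(\one-\Pi_\ell)fu(t)=O(\tau^{-\infty})$.
\end{lemma}

\begin{proof}
Let $K:=\tau^{2\eps}$, $r:=\tau^\eps$ and $m\in\mathbb N$. We choose radial functions $g_0,\dots,g_m$ on $\R^n$, with values in $[0,1]$ and satisfying (\ref{g}) uniformly, such that:
\begin{itemize}
\item[-] all $g_i$ are supported in $\{3\alpha v\leq|k|\leq2K\}$,
\item[-] $g_0=1$ on $\{4\alpha v\leq|k|\leq K\}$,
\item[-] $g_{i+1}=1$ within a fixed distance $c_m>0$ of $\supp g_i$.
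\end{itemize}
We set
\[
A_i:=(\one-\Pi_{2^{-i}\ell})\,g_i(p^a),\qquad W_r:=\big(1-\eta(x^a/r)\big)W .
\]
By (\ref{high}) it suffices to estimate $A_0u$.

We claim that for $i<m$, in operator norm,
\begin{equation}\label{nested}
A_iW=A_iW_rA_{i+1}+O(\tau^{-\infty}).
\end{equation}
Indeed, $A_i(W-W_r)=O(\tau^{-\infty})$ by Lemma~\ref{angular}~(1), since $rK/\ell=\tau^{-\eps}$. Next, $A_iW_r\Pi_{2^{-i-1}\ell}=O(\tau^{-\infty})$ by Lemma~\ref{angular}~(2). Finally $g_i(p^a)W_r(\one-g_{i+1}(p^a))=O(r^{-\infty})$ by the commutator expansion, because $\partial^\gamma W_r=O(r^{-|\gamma|})$. These three bounds give (\ref{nested}).

The function $A_iu$ vanishes at time $T$ and solves $(\ii\partial_t-\frac12p^2)A_iu=A_iWu$. Moreover $\jap{x^a}^{2\nu}|W_r|\leq Cr^{-\mu/2}$. Let $\|\cdot\|_Y$ be the norm of Lemma~\ref{smoothing} on the interval $[T,\tau]$. That lemma and (\ref{nested}) give
\[
\|A_iu\|_Y\leq C_mr^{-\mu/2}\|A_{i+1}u\|_Y+O(\tau^{-\infty}).
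\]
Here the contribution of the error term in (\ref{nested}) is estimated by unitarity. Since $\|A_mu\|_Y\leq2\tau^{1/2}$, we obtain $\|A_0u\|_Y\leq C_m\tau^{1/2-m\eps\mu/2}$. This proves the lemma, as $m$ is arbitrary.
\end{proof}

\subsection{Absence of recollisions}

We now show that, up to a small error, $\Phi_j(\tau_j)$ is made of wave packets which stay away from all collision planes. It is here that we need $n\geq2$.

\begin{proposition}\label{miss}
Let $\tau:=\tau_j$. There is a free wave $\Psi_j(t)$, $t\geq\tau$, such that uniformly in $j$
\begin{gather}
\|\Phi_j(\tau)-\Psi_j(\tau)\|\leq C\tau^{-2\kappa},\label{jump}\\
\|\jap{x^b}^{-1-\mu}\Psi_j(t)\|\leq C(t\tau^{-\delta})^{-1-\mu}\quad\text{for all pairs }b\text{ and all }t\geq\tau.\label{safe}
\end{gather}
\end{proposition}

\begin{proof}
We write $\Phi:=\Phi_j(\tau)$ and $K:=\tau^{2\eps}$, and set
\[
\varrho(y,k):=\min_{s\in[t_j,t_{j+1}]}|y^a-(\tau-s)k^a| .
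\]
We introduce the sets
\begin{align*}
\cZ&:=\big\{(y,k):|y_a|\leq3v\tau,\ |k|\leq2K,\ |k^a|\geq1,\ \varrho(y,k)\leq2\tau^{1-\delta}\big\},\\
\cG&:=\big\{(y,k)\in\cZ:|y^b+(t-\tau)k^b|\geq2t\tau^{-\delta}\text{ for all pairs }b\text{ and all }t\geq\tau\big\}.
\end{align*}
The set $\cZ$ is invariant under rotations of the pair $a$ and is contained in $\{|z|\leq\tau^2\}$. We define
\[
\Psi_j(t):=U_0(t-\tau)\Op_\tau(\cG)\Phi .
\]
Since $\delta<1/4$, Lemma~\ref{transport} shows that $\Psi_j(t)$ is concentrated in $\{|x^b|\geq t\tau^{-\delta}\}$ for each $b$. This gives (\ref{safe}). The proof of (\ref{jump}) takes three steps.

\emph{Step 1.} We show that
\begin{equation}\label{outside}
\m_\tau[\Phi](\cZ^c)=O(\tau^{-\infty}).
\end{equation}
The region $|y_a|>3v\tau$ has measure $O(\tau^{-\infty})$ by Lemma~\ref{locations}~(1). So has the region $|k|>2K$, by (\ref{high}) and (\ref{Phi}). The region $|k^a|<1$ has measure zero, because of the factor $f$.

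Consider a remaining point $z=(y,k)\notin\cZ$, so that $\varrho(z)>2\tau^{1-\delta}$. By (\ref{Phi}),
\[
|(\phi^\tau_z|\Phi)|\leq\int_{t_j}^{t_{j+1}}\|W(s)U_0(s-\tau)f\phi^\tau_z\|\,ds .
\]
The support of $W(s)$ is at distance at least $\varrho(z)/2$ from $y-(\tau-s)k$. The vector $f\phi^\tau_z$ is a wave packet whose profile has the same Fourier support as $\phi$ and uniformly bounded Fourier derivatives. So (\ref{packet}) gives
\[
|(\phi^\tau_z|\Phi)|\leq C_m\tau\,\big(\varrho(z)/\sqrt\tau\big)^{-m}.
\]
The variables $y_a$ and $k$ are bounded by powers of $\tau$, and $\varrho(z)\geq|y^a|-2K\tau$. Integrating the square of the last bound, we obtain (\ref{outside}).

\emph{Step 2.} We show that for all $z$
\begin{equation}\label{narrow}
\int\one(Rz\in\cZ\setminus\cG)\,dR\leq C\tau^{-(\delta-\kappa)/2}.
\end{equation}
By the invariance of $\cZ$ we may assume that $z=(y,k)\in\cZ$. We fix $s\in[t_j,t_{j+1}]$ at which the minimum $\varrho(z)$ is attained. Then for $t\geq\tau$
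\begin{equation}\label{radial}
\big|y^a+(t-\tau)k^a-(t-s)k^a\big|\leq2\tau^{1-\delta}\leq2t\tau^{-\delta}.
\end{equation}
By (\ref{delay}) we have $(t-s)|k^a|\geq\frac12t\tau^{-\kappa}$, and $\kappa<\delta$. So the condition in $\cG$ with $b=a$ holds at $Rz$ for every $R$.

Suppose that the condition fails at $Rz$ for some $b\neq a$ and some $t\geq\tau$. By (\ref{jacobi}) and (\ref{radial}),
\[
\big|c_{ab}(t-s)Rk^a+d_{ab}\big(y_a+(t-\tau)k_a\big)\big|\leq4t\tau^{-\delta}.
\]
We divide by $c_{ab}(t-s)$ and use (\ref{delay}) again:
\[
\Big|Rk^a+\frac{d_{ab}}{c_{ab}}\Big(k_a+\frac{y_a-(\tau-s)k_a}{t-s}\Big)\Big|\leq C\tau^{\kappa-\delta}.
\]
Thus $Rk^a$ lies within distance $C\tau^{\kappa-\delta}$ of a straight line which depends on $z$ and $b$, but not on $R$ or $t$. Since $n\geq2$, this line is contained in an affine hyperplane. The vector $Rk^a$ is uniformly distributed on a sphere of radius at least $1$. The part of such a sphere within distance $\lambda$ of a hyperplane has relative measure at most $C\lambda^{1/2}$. This proves (\ref{narrow}).

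\emph{Step 3.} Let $\ell:=\tau^{4\eps}$. By Lemma~\ref{low} and the second line of (\ref{Phi}), we have $\Phi=\Pi_\ell\Phi+O(\tau^{-\infty})$. Using (\ref{op-m}), (\ref{outside}), Lemma~\ref{averaging} and (\ref{narrow}), we get
\[
\|\Phi-\Psi_j(\tau)\|^2\leq\m_\tau[\Phi](\cG^c)\leq\m_\tau[\Pi_\ell\Phi](\cZ\setminus\cG)+O(\tau^{-\infty})\leq C\tau^{8n\eps-(\delta-\kappa)/2}.
\]
Since $8n\eps\leq3\kappa$ and $\delta-\kappa=15\kappa$, the right hand side is at most $C\tau^{-4\kappa}$.
\end{proof}

\subsection{Comparison with the full dynamics}

\begin{proof}[Proof of Prop.~\ref{stable}]
At each time $\tau_j$ we replace $\Phi_j$ by $\Psi_j$. This gives the approximate solution
\begin{align*}
\tilde u(t)&:=u(t)-\sum_{\tau_j\leq t}\big(\Phi_j(t)-\Psi_j(t)\big)\\
&\phantom{:}=(\one-f)u(t)+\sum_{t_j\leq t<\tau_j}\Phi_j(t)+\sum_{\tau_j\leq t}\Psi_j(t).
\end{align*}
For $t\geq\tau_j$ the difference $\Phi_j-\Psi_j$ is a free wave, so its norm is constant. By (\ref{jump}) and (\ref{sum}),
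\begin{equation}\label{close}
\sup_{t\geq T}\|u(t)-\tilde u(t)\|\leq\sum_j\|\Phi_j(\tau_j)-\Psi_j(\tau_j)\|\leq CT^{-\kappa}.
\end{equation}
The same sum bounds the total size of the jumps of $\tilde u$. Between the jumps we have $(\ii\partial_t-\frac12p^2)\tilde u=Wu$, and therefore
\[
(\ii\partial_t-H)\tilde u=W(u-\tilde u)+(W-V_a)\tilde u-I_a\tilde u .
\]

The first term is estimated by Lemma~\ref{locations}~(4) and (\ref{safe}); there are at most $Ct$ indices $j$ with $\tau_j\leq t$. The second term is $O(t^{-1-\mu/2})$. The third is estimated by Lemma~\ref{locations}~(2), (3) and (\ref{safe}); there are at most two indices with $t_j\leq t<\tau_j$. Altogether,
\[
\|(\ii\partial_t-H)\tilde u(t)\|\leq Ct^{-1-\mu/2}+C\sum_{\tau_j\leq t}(t\tau_j^{-\delta})^{-1-\mu}.
\]
Since $\delta(1+\mu)\leq\mu/2$, integration and (\ref{sum}) give
\[
\int_T^\infty\|(\ii\partial_t-H)\tilde u(t)\|\,dt\leq CT^{-\mu/2}+C\sum_j\tau_j^{-\mu/2}\leq CT^{\kappa-\mu/2}\leq CT^{-\kappa}.
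\]
We have $\tilde u(T)=\varphi$. Applying Duhamel's formula on each interval between jumps, we obtain
\[
\sup_{t\geq T}\|U(t,T)\varphi-\tilde u(t)\|\leq CT^{-\kappa}.
\]
Together with (\ref{close}) and (\ref{truncation}) this proves the proposition, and with it Thms.~\ref{no-ie} and \ref{AC}.
\end{proof}

\appendix

\section{Estimates for the free equation with a source}\label{app}

In this appendix $g$ is a smooth function on $\R^n$ such that
\begin{equation}\label{g}
|\partial^\gamma g(k)|\leq C_\gamma\jap{k}^{-|\gamma|}\quad\text{for all }\gamma .
\end{equation}
The constants below depend on $g$ only through the $C_\gamma$.

\begin{lemma}\label{kernel}
Let $k_s(x-x')$ be the integral kernel of $\e^{-\ii s(p^a)^2/2}g(p^a)$ on $L^2(X^a)$, and let $m\in\mathbb N$.

\emph{(1)} If $\supp g\subset\{|k|\leq\lambda\}$, then $|k_s(x)|\leq C_m\lambda^n|x|^{-m}$ for $|x|\geq\max(1,\frac98\lambda|s|)$, provided $\lambda\geq1$.

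\emph{(2)} If $\supp g\subset\{|k|\geq1\}$, then $|k_s(x)|\leq C_m|s|^{-m}$ for $|s|\geq1$ and $|x|\leq|s|/2$.
\end{lemma}

\begin{proof}
On $\supp g$, the gradient of the phase $x\cdot k-sk^2/2$ has length at least $|x|/9$ in case (1), and at least $|s||k|/2$ in case (2). Both bounds follow by repeated integration by parts.
\end{proof}

\begin{lemma}\label{smoothing}
Let $\supp g\subset\{|k|\geq1\}$ and $J=[T,\tau]$. For $w:J\to\cH$ we set
\[
\|w\|_Y:=\|w\|_{L^\infty(J;\cH)}+\|\jap{x^a}^{-\nu}w\|_{L^2(J;\cH)} .
\]
If $(\ii\partial_t-\frac12p^2)w=g(p^a)h$ and $w(T)=0$, then
\[
\|w\|_Y\leq C\|\jap{x^a}^{\nu}h\|_{L^2(J;\cH)},
\]
with $C$ independent of $J$.
\end{lemma}

\begin{proof}
The factor $\e^{-\ii tp_a^2/2}$ commutes with the weights and can be removed. Since $\nu>1/2$, the limiting absorption principle for the free Laplacian away from zero energy \cite{Ag75} gives
\[
\sup_{\zeta\notin\R}\big\|\jap{x^a}^{-\nu}g(p^a)\big(\tfrac12(p^a)^2-\zeta\big)^{-1}\jap{x^a}^{-\nu}\big\|\leq C .
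\]
By Plancherel's theorem in $t$, as in \cite{Ka66}, this implies the bound on $\jap{x^a}^{-\nu}w$. The $L^\infty$ bound then follows from
\[
\frac d{dt}\|w\|^2\leq C\|\jap{x^a}^{-\nu}w\|\,\|\jap{x^a}^{\nu}h\| .\qedhere
\]
\end{proof}

\begin{thebibliography}{SiSo87}

\bibitem[Ag75]{Ag75} S. Agmon: \emph{Spectral properties of Schr\"odinger operators and scattering theory}. Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{2}, (1975) 151--218.

\bibitem[Bo99]{Bo99} J. Bourgain: \emph{On growth of Sobolev norms in linear Schr\"odinger equations with smooth time dependent potential}. J. Anal. Math. \textbf{77}, (1999) 315--348.

\bibitem[DG97]{DG97} J. Derezi\'nski and C. G\'erard: \emph{Scattering theory of classical and quantum $N$-particle systems}. Springer, 1997.

\bibitem[DG12]{DG12} W. Dybalski and C. G\'erard: \emph{Towards asymptotic completeness of two-particle scattering in local relativistic QFT}. Preprint 2012; Commun. Math. Phys. \textbf{326}, (2014) 81--109.

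\bibitem[En83]{En83} V. Enss: \emph{Completeness of three-body quantum scattering}. In: Dynamics and processes, Lecture Notes in Math. \textbf{1031}, Springer, 1983, pp. 62--88.

\bibitem[Gr90]{Gr90} G. M. Graf: \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}. Commun. Math. Phys. \textbf{132}, (1990) 73--101.

\bibitem[Ho79]{Ho79} J. S. Howland: \emph{Scattering theory for Hamiltonians periodic in time}. Indiana Univ. Math. J. \textbf{28}, (1979) 471--494.

\bibitem[IO72]{IO72} R. J. Iorio and M. O'Carroll: \emph{Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials}. Commun. Math. Phys. \textbf{27}, (1972) 137--145.

\bibitem[Ka66]{Ka66} T. Kato: \emph{Wave operators and similarity for some non-selfadjoint operators}. Math. Ann. \textbf{162}, (1966) 258--279.

\bibitem[MS04]{MS04} J. S. M\o ller and E. Skibsted: \emph{Spectral theory of time-periodic many-body systems}. Adv. Math. \textbf{188}, (2004) 137--221.

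\bibitem[Na86]{Na86} S. Nakamura: \emph{Asymptotic completeness for three-body Schr\"odinger equations with time-periodic potentials}. J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{33}, (1986) 379--402.

\bibitem[SiSo87]{SiSo87} I. M. Sigal and A. Soffer: \emph{The $N$-particle scattering problem: asymptotic completeness for short-range systems}. Ann. of Math. \textbf{126}, (1987) 35--108.

\bibitem[Sk26]{Sk26} E. Skibsted: \emph{Finite energy subspace for time-periodic Schr\"odinger operators}. Preprint arXiv:2602.05719.

\bibitem[Ya77]{Ya77} K. Yajima: \emph{Scattering theory for Schr\"odinger equations with potentials periodic in time}. J. Math. Soc. Japan \textbf{29}, (1977) 729--743.

\bibitem[Zw12]{Zw12} M. Zworski: \emph{Semiclassical analysis}. Graduate Studies in Mathematics \textbf{138}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
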